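\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dd}{\,\mathrm d}
\numberwithin{equation}{section}
\title[A Linearization Inequality for Sandpiles]{A Linearization Inequality for Sandpiles\\ and the Avalanche Exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
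We prove an inequality that compares the topplings of the stationary Abelian sandpile on a finite network with the Green function of a partly hidden spanning tree.
We apply it on $\ZZ^3$ to toppling kernels of order $|x|^{-5}(\log|x|)^{-\kappa}$, $\kappa>1$. These have finite variance and include arbitrarily small perturbations of the Bak--Tang--Wiesenfeld rule.
First, a vertex $x$ topples with probability $|x|^{-1}$, up to logarithmic factors.
Second, the avalanche size has tail $n^{-1/3}$, up to logarithmic factors, which is the predicted three-dimensional exponent $\tau=4/3$.
The unperturbed nearest-neighbor rule is not covered.
\end{abstract}
\maketitle

\section{Introduction}

Fix a finite set $V$, a sink $\partial\notin V$, and a Markov kernel $J(x,y)$, $x\in V$, $y\in V\cup\{\partial\}$. We assume that $J$ is symmetric on $V$ and that $\partial$ can be reached from every vertex. Loops are allowed. Put $\Delta=I-J$ on $V$ and $G=\Delta^{-1}$.
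In the Abelian sandpile with real heights~\cite{Dhar,Gab}, a vertex $x$ whose height exceeds $\Delta(x,x)$ topples by sending mass $J(x,y)$ to each $y\ne x$. Mass sent to $\partial$ is lost.
The stationary law is uniform on the stable configurations $\eta$ for which no nonempty $A\subseteq V$ satisfies $\eta(x)\le\sum_{y\in A\setminus\{x\}}J(x,y)$ for all $x\in A$.
For the nearest-neighbor kernel, the integer parts of the rescaled heights follow the rule of Bak, Tang and Wiesenfeld~\cite{BTW}.

Add mass $t$ at a vertex $o$ of a stationary configuration. Let $N_t(x)$ be the resulting number of topplings at $x$, and write $N=N_1$. Dhar's formula~\cite{Dhar} is
\begin{equation}\label{eq:dhar}
 \EE N_t(x)=tG(x,o).
\end{equation}
It bounds $\PP(N(x)\ge1)$ from above. For a matching lower bound, one has to show that the mean is not carried by rare avalanches in which $x$ topples many times.

Split $J=J'+J''$ into two nonnegative kernels, not necessarily symmetric, and set $m(x)=\sum_yJ''(x,y)$. Suppose that $m(o)=1$, and that $J''(x,\partial)>0$ whenever $m(x)>0$.
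Sample a spanning tree oriented towards $\partial$, with probability proportional to the product of its weights $J(x,y)$. Independently \emph{hide} each of its edges $(x,y)$ with probability $J''(x,y)/J(x,y)$.
Let $\omega(x)=*$ if the edge out of $x$ is hidden, and call $x$ a \emph{star} in that case. Otherwise let $\omega(x)$ be the head of that edge.
The \emph{$\omega$-walk} follows the visible edges and jumps afresh from the stars. Its kernel and Green function are
\begin{equation}\label{eq:walk}
 P^\omega(x,\cdot)=
 \begin{cases}\delta_{\omega(x)},&\omega(x)\ne *,\\
 p(x,\cdot):=J''(x,\cdot)/m(x),&\omega(x)=*,\end{cases}
 \qquad g^\omega=(I-P^\omega)^{-1}\ \text{ on }V.
\end{equation}

Our main tool says that the sandpile responds to added mass like this linear system, with an error that does not grow with $t$.

\begin{theorem}[Linearization inequality]\label{thm:linear}
The sandpile can be coupled with a process $(g_s)_{s\ge0}$, each $g_s$ having the law of $g^\omega(\cdot,o)$, so that for all $t\ge0$ and $x\in V$,
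\begin{equation}\label{eq:linear}
 \EE\left|N_t(x)-\int_0^tg_s(x)\dd s\right|\le2+4\,Gm(x),
 \qquad Gm(x):=\sum_yG(x,y)m(y).
\end{equation}
Consequently, if $0<\gamma\le1$ and $\PP(g^\omega(x,o)\ge\gamma)\ge1/2$, then
\begin{equation}\label{eq:toppling}
 \PP(N(x)\ge1)\ge\frac{\gamma}{80\,(1+Gm(x))}.
\end{equation}
\end{theorem}

The proof describes the sandpile through random phases, as in the theory of charge density waves~\cite{NM}. It then combines the least action principle~\cite{FLP}, the burning bijection~\cite{MD}, and the piecewise linear interpolation that underlies the Lov\'asz extension~\cite{Lov}.
Hiding more edges makes $g^\omega$ less random but increases the error $Gm$, so the inequality is useful when a few hidden edges suffice.

We give two applications in three dimensions. Write $B(y,r)=\{z\in\ZZ^3:|z-y|\le r\}$ and $B_r=B(0,r)$. Let $J(x,y)=J(y-x)$, where $J$ is a symmetric probability distribution on $\ZZ^3$ with
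\begin{equation}\label{eq:kernel}
 J(x)\asymp(1+|x|)^{-5}\bigl(\log(2+|x|)\bigr)^{-\kappa}
 \qquad\text{for some }\kappa>1.
\end{equation}
We take $o=0$ and let the complement of $V\subset\ZZ^3$ be the sink.
Such a kernel has finite variance, so its random walk scales to Brownian motion. If $J$ satisfies \eqref{eq:kernel} and $J_{\rm nn}$ is the nearest-neighbor kernel, then $(1-\varepsilon)J_{\rm nn}+\varepsilon J$ satisfies it for every $\varepsilon\in(0,1]$.

\begin{theorem}\label{thm:point}
Assume \eqref{eq:kernel}. There is $C=C(J)$ such that, for all sufficiently large $|x|$ and every finite $V\supseteq B_{10|x|}$,
\begin{equation}\label{eq:point}
 |x|^{-1}(\log|x|)^{-C}\le\PP(N(x)\ge1)\le C|x|^{-1}.
\end{equation}
\end{theorem}

Thus, given that $x$ topples, it topples only polylogarithmically many times on average.
For the nearest-neighbor model, Hutchcroft~\cite{Hut} obtained the mean-field avalanche exponents in dimensions $d\ge5$, and Bhupatiraju, Hanson and J\'arai~\cite{BHJ} proved non-matching bounds in low dimensions.
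In $\ZZ^3$, the last wave of an avalanche reaches distance $R$ with probability $R^{\beta-3+o(1)}$, where $\beta$ is the growth exponent of loop-erased random walk~\cite{BHJ,LLS}.
Cai's quadratic ancestor inequality~\cite{Cai} gives $\beta\ge3/2$, and hence the lower bound $R^{-3/2+o(1)}$. Since $\beta\le5/3$~\cite{Law}, no estimate on $\beta$ can bring this argument to the exponent $1$.

The second application concerns the size of the avalanche. Let $\Av=\{x:N(x)\ge1\}$ and $\|N\|=\sum_xN(x)$.

\begin{theorem}\label{thm:size}
Assume \eqref{eq:kernel}. There is $C=C(J)$ such that, for all sufficiently large $n$ and every finite $V\supseteq B_n$,
\begin{equation}\label{eq:size}
 n^{-1/3}(\log n)^{-C}\le\PP(|\Av|\ge n)\le\PP(\|N\|\ge n)\le Cn^{-1/3}.
\end{equation}
\end{theorem}

In the usual notation, where the tail is $n^{1-\tau}$, this is the value $\tau=4/3$ predicted for three dimensions in~\cite{KLGP}.
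Li, Liu and Shiraishi~\cite{LLS} found the corresponding exponents for a single wave. Their first version also announced the nearest-neighbor avalanche exponents, which the revised version poses as an open question.
Theorems~\ref{thm:point} and~\ref{thm:size} answer that question, for the toppling probability and the size, for the kernels \eqref{eq:kernel}. Our lower bounds use the long edges, and the nearest-neighbor case remains open; see Remark~\ref{rem:nn}.
For exact exponents in directed and hierarchical models, see~\cite{DR,CCC}, and for recent progress in $\ZZ^2$, see~\cite{BR}.

\smallskip
\paragraph{\textbf{Organization of the paper}}
Section~\ref{sec:linear} establishes Theorem~\ref{thm:linear}. Theorem~\ref{thm:point} is derived from it in Section~\ref{sec:point}, and Theorem~\ref{thm:size} in Section~\ref{sec:size}.
Section~\ref{sec:further} treats heavier and lighter tails. In particular, $\tau=2-\alpha/3$ for kernels of order $|x|^{-3-\alpha}$ with $3/2<\alpha<2$ (Theorem~\ref{thm:stable}).

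\section{The linearization inequality}\label{sec:linear}

Let $L$ be a matrix indexed by a finite set $D$, with nonpositive off-diagonal entries and nonnegative row sums.
A nonempty set $A\subseteq D$ is \emph{forbidden} for $\xi\in\RR^D$ if $\xi\ge L\one_A$ on $A$. Let $\cS(L)$ be the set of $\xi\ge0$ with no forbidden set.

Suppose that $L$ is invertible, so that $L^{-1}\ge0$, and let $\theta$ be uniform on $(\RR/\ZZ)^D$. For $f\in\RR^D$, consider the functions $u\equiv\theta\pmod1$ with $Lu\ge f$. They form a nonempty family that is bounded below and closed under minima. Denote its least element by $\mathsf u(f)$.
The map $\mathsf u$ is increasing. Translating $\theta$ shows that
\begin{equation}\label{eq:shift}
 \mathsf u(f_0+\cdot)-L^{-1}f_0\overset{d}{=}\mathsf u(\cdot)
 \qquad\text{for every }f_0\in\RR^D.
\end{equation}
The next lemma is the burning bijection of~\cite{Dhar,MD,Gab}, in the form that we need.

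\begin{lemma}\label{lem:burn}
\textup{(i)} The volume of $\cS(L)$ is $\det L$. If $L$ is invertible, then $L\mathsf u(f)-f$ is uniform on $\cS(L)$.

\textup{(ii)} Let $L$ be invertible and $L\one=b_0+\dots+b_n$ with all $b_i\ge0$. Give the directed edge $(x,y)$, $x\ne y$, the weight $-L(x,y)$, and join $x$ to a root $i$ with weight $b_i(x)$. Then
\[
 \mathsf u(f+b_1+\dots+b_i)-\mathsf u(f+b_1+\dots+b_{i-1})=\one_{W_i},\qquad1\le i\le n,
\]
where $W_1,\dots,W_n$ are distributed as the trees of the roots $1,\dots,n$ in the weighted spanning forest oriented towards the roots $0,\dots,n$.
\end{lemma}

\begin{proof}
Let $u\equiv\theta$ and $\xi=Lu-f\ge0$. If $A$ is forbidden for $\xi$, then $u-\one_A$ is a smaller solution.
Conversely, suppose that $u'$ is a solution and $k=\max(u-u')\ge1$. On $A=\{u-u'=k\}$ we have $\xi\ge L(u-u')\ge L\one_A$, so $A$ is forbidden.
Thus $u=\mathsf u(f)$ exactly when $\xi\in\cS(L)$. This makes $\cS(L)$ a fundamental domain for $L\ZZ^D$ and proves (i) for invertible $L$. If $L$ is singular, some set $A$ has $L\one_A=0$ on $A$, and $\cS(L)$ is empty.

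For (ii), put $\xi=L\mathsf u(f)-f$. Light the roots in the order $1,\dots,n,0$. At each stage, repeatedly burn any vertex $x$ whose edges to lit roots and burnt vertices have total weight greater than $\xi(x)$. Having no forbidden set means that everything eventually burns.
Since $\mathsf u(f)+1$ solves $Lu\ge f+b_1+\dots+b_n$, no value of $\mathsf u$ rises by more than one. The vertices that rise at stage $i$ are therefore those that burn at that stage.

Fix the sets $W_1,\dots,W_n,W_0$ burnt at the successive stages. For $x\in W_i$, subtract from $\xi(x)$ the weight of its edges to the roots and sets of earlier stages. This partition occurs exactly when, for each $i$, the remainder on $W_i$ belongs to $\cS(L_i)$, where $L_i$ is the Laplacian of the network on $W_i$ with the single root $i$.
By (i), it has probability $\prod_i\det L_i/\det L$. The matrix-tree theorem completes the proof.
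\end{proof}

Apply this with $L=\Delta$, and write $u_t=\mathsf u(t\delta_o)$. The heights $\eta(x)=\Delta(x,x)-\Delta u_0(x)$ are stationary by Lemma~\ref{lem:burn}(i). The least action principle~\cite{FLP} says that $N_t$ is the least nonnegative integer function $w$ with $\Delta(u_0+w)\ge t\delta_o$. Hence
\begin{equation}\label{eq:odometer}
 N_t=u_t-u_0.
\end{equation}
By \eqref{eq:shift}, the increments $u_{k+1}-u_k$ all have the law of $N$.

Let $\QQ$ be the product law under which $\omega(x)=y$ with probability $J'(x,y)$ and $\omega(x)=*$ with probability $m(x)$. Summing over the hidden edges with the matrix-tree theorem gives
\begin{equation}\label{eq:planted}
 \PP(\omega)=\QQ(\omega)\,\frac{\det(I-P^\omega)}{\det\Delta}.
\end{equation}
The determinant is positive exactly when the visible edges contain no cycle.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Put $S=\{x:m(x)>0\}$, $L'=I-J'$ and $G'=(L')^{-1}$. For $v\in\RR^S$, let $mv$ be the pointwise product, extended by zero to $V$. We regard $p$ as a map from $\RR^V$ to $\RR^S$. Its row sums are less than one.

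\emph{The massive problem.}
With the same phases $\theta$, let $U(v)$ be the least $u\equiv\theta$ with $L'u\ge mv$. Then $U$ is increasing, and $U(v+\one)\le U(v)+1$ because $L'\one\ge m$. We claim that
\begin{equation}\label{eq:fixed}
 u_t=U(v_t),\qquad\text{where }v_t=pu_t+t\delta_o.
\end{equation}
Indeed, $\Delta u_t\ge t\delta_o$ reads $L'u_t\ge mv_t$, so $U(v_t)\le u_t$. It follows that
\[
 L'U(v_t)\ge J''u_t+t\delta_o\ge J''U(v_t)+t\delta_o,
\]
which gives $U(v_t)\ge u_t$.

\emph{Interpolation.}
Let $\vartheta$ be uniform on $(\RR/\ZZ)^S$ and independent of $\theta$. Let $\lfloor\cdot\rfloor$ round each coordinate down to the lattice $\vartheta+\ZZ^S$, and define
\[
 \bar U(v)=\int_0^1U(\lfloor v+s\one\rfloor)\dd s.
\]
This map is continuous, piecewise linear and increasing, and $|\bar U-U|\le1$.
As $s$ runs from $0$ to $1$, the coordinates of $\lfloor v+s\one\rfloor$ rise by one in some order. Apply Lemma~\ref{lem:burn}(ii) in that order, with one root $m(y)\delta_y$ for each $y\in S$. It shows that the Jacobian of $\bar U$ at a fixed $v$ is
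\[
 A_v(x,y)=\one_{\{x\in W_y\}}.
\]
This matrix is distributed as
\[
 A^\omega(x,y)=\one_{\{\text{the visible path from $x$ ends at the star $y$}\}}
\]
when $\omega$ has law $\QQ$ conditioned to have no cycle. That event has $\QQ$-probability $\det L'$.

Set $\Phi(v)=v-p\bar U(v)$ and $\Phi_0=I-pG'm$. Since $p\bar U$ is an increasing contraction in the supremum norm, $\Phi$ is a bi-Lipschitz bijection of $\RR^S$ with increasing inverse. The difference $\Phi-\Phi_0$ is bounded by a deterministic constant. Moreover,
\[
 \det\Phi_0=\det(I-G'J'')=\frac{\det\Delta}{\det L'},
 \qquad G'm=G\,m\,\Phi_0 .
\]
Put $\bar u(\nu)=\bar U(\Phi^{-1}\nu)$. Translating $\theta$ and $\vartheta$ shows that $\bar U(v+\cdot)-G'(mv)$ has the law of $\bar U$, for every $v$. Therefore the law of $A_{\Phi^{-1}\nu}$ does not depend on $\nu$, and
\begin{equation}\label{eq:mean}
 \EE\bar u(\nu)-\EE\bar u(0)=G(m\nu).
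\end{equation}

\emph{The law of the Jacobian.}
For a function $f$ and a cube $Q\subset\RR^S$, a change of variables gives
\[
 \int_Qf(A_{\Phi^{-1}\nu})\dd\nu=\int_{\Phi^{-1}Q}f(A_v)\det(I-pA_v)\dd v.
\]
The sets $\Phi^{-1}Q$ and $\Phi_0^{-1}Q$ agree outside a boundary layer of bounded width. Take expectations, divide by the volume of $Q$, and let $Q$ grow. We obtain
\[
 \EE f(A_{\Phi^{-1}\nu})=\frac{\det L'}{\det\Delta}\,\EE\bigl[f(A_0)\det(I-pA_0)\bigr].
\]
When the visible edges contain no cycle, eliminating the vertices that are not stars gives
\[
 \det(I-pA^\omega)=\det(I-P^\omega),\qquad
 A^\omega(I-pA^\omega)^{-1}\delta_o=g^\omega(\cdot,o).
\]
By \eqref{eq:planted}, $A_{\Phi^{-1}\nu}$ is thus distributed as $A^\omega$ under $\PP$. The chain rule now shows that
\[
 g_s:=\frac{\mathrm d}{\mathrm ds}\bar u(s\delta_o)
\]
has the law of $g^\omega(\cdot,o)$.

\emph{Comparison.}
By \eqref{eq:fixed}, $|\Phi(v_t)-t\delta_o|=|p(U(v_t)-\bar U(v_t))|\le1$. Hence both $\bar U(v_t)$ and $\bar u(t\delta_o)$ lie between $\bar u(t\delta_o-\one)$ and $\bar u(t\delta_o+\one)$. Together with \eqref{eq:mean}, this yields
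\[
 \EE|u_t(x)-\bar u(t\delta_o)(x)|\le1+2\,Gm(x).
\]
Using this at times $0$ and $t$ in \eqref{eq:odometer} proves \eqref{eq:linear}.

For \eqref{eq:toppling}, put $\mathcal E=2+4\,Gm(x)$ and $n=\lceil4\mathcal E/\gamma\rceil\le5\mathcal E/\gamma$. By \eqref{eq:linear},
\[
 \EE\min\{N_n(x),n\gamma\}\ge\int_0^n\EE\min\{g_s(x),\gamma\}\dd s-\mathcal E\ge n\gamma/4.
\]
Thus $1/4\le\PP(N_n(x)\ge1)\le n\PP(N(x)\ge1)$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:point}}\label{sec:point}

With Section~\ref{sec:further} in view, we allow any symmetric probability distribution $J$ on $\ZZ^3$ such that
\begin{equation}\label{eq:general}
 J(x)\asymp j(1+|x|),\qquad j(r)=r^{-3-\alpha}/\chi(r),
\end{equation}
in one of the following two cases:
\begin{itemize}
\item $\alpha=2$, and $\chi\ge1$ is nondecreasing, with $\int_1^\infty\frac{\mathrm dr}{r\chi(r)}<\infty$ and $\chi(ur)\le Cu^{1/100}\chi(r)$ for $u,r\ge1$;
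\item $3/2<\alpha<2$ and $\chi\equiv1$.
\end{itemize}
The kernels \eqref{eq:kernel} have $\alpha=2$ and $\chi(r)=(1+\log r)^\kappa$. Constants $c,C$ may depend on $J$, but never on $V$.
Let $G_\infty\ge G$ be the Green function of $J$ on $\ZZ^3$. In both cases,
\begin{equation}\label{eq:green}
 \sum_{|z|\le r}|z|^2J(z)\le Cr^{2-\alpha},\qquad
 G_\infty(y,z)\le C(1+|y-z|)^{\alpha-3};
\end{equation}
for the second bound, see~\cite[P26.1]{Spi} and~\cite[Theorem~1.1]{BL}.
With \eqref{eq:dhar}, this gives the upper bound in \eqref{eq:point}. The lower bound is a special case of the following.

\begin{proposition}\label{prop:lower}
Assume \eqref{eq:general}. Let $R=|x|$ be sufficiently large and put $\Lambda=\chi(R)(\log R)^3$. For every finite $V\supseteq B_{10R}$,
\[
 \PP(N(x)\ge1)\ge c\Lambda^{-151}R^{\alpha-3}.
\]
\end{proposition}

For $s\ge1$, define the part of $J$ of range at least $s$ by
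\[
 J_s=\min\{J,\|J\|_\infty\, j(s)/j(1)\},\qquad m_s=\sum_zJ_s(z),\qquad p_s=J_s/m_s.
\]
Then $J_1=J$, the kernel $J_s$ decreases with $s$, and $J'_s:=J-J_s$ is supported in $B_{Cs}$. Also,
\begin{equation}\label{eq:Js}
 m_s\asymp s^{-\alpha}/\chi(s),\qquad p_s(z)\asymp s^{-3}\,j(s+|z|)/j(s).
\end{equation}
We first show that a branch of the tree is unlikely to travel much farther than $s$ using $J'_s$ alone.
For a self-avoiding path $\eta$, let $\eta^-$ be its set of vertices other than the last one, and let $J'_s(\eta)$ be the product of its edge weights. A subscript on a matrix denotes a principal submatrix.

\begin{lemma}\label{lem:short}
Let $R$ be large, $s\ge1$, $\Lambda s\le2R$ and $y\in\ZZ^3$. Summing over the self-avoiding paths from $y$ that end on first leaving $B(y,\Lambda s)$, we have
\[
 \sum_\eta J'_s(\eta)\det(G_\infty)_{\eta^-}\le R^{-20}.
\]
\end{lemma}

\begin{proof}
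Choose a constant $s_0$ such that $J'_{s_0}\ge J/2$ on the unit vectors. If $s<s_0$, we may enlarge $J'_s$ to $J'_{s_0}$, which affects only the constants below. So assume $s\ge s_0$, and put $M=s^{-\alpha}$.
For $q\in[-\pi,\pi]^3$, let
\[
 \phi'(q)=\sum_zJ'_s(z)(1-\cos q\cdot z),\qquad
 \phi_s(q)=\sum_zJ_s(z)(1-\cos q\cdot z).
\]
By \eqref{eq:green} and \eqref{eq:Js},
\[
 c|q|^2\le\phi'\le CMs^2|q|^2,\qquad
 \phi_s\ge cM\min\{1,s^2|q|^2\}/\chi(R).
\]
Hence $\phi_s/(\phi'+\phi_s)\ge\varepsilon M/(\phi'+M)$ with $\varepsilon=c/\chi(R)$. Equivalently,
\[
 \frac1{\phi'+\phi_s}\le\frac{1-\varepsilon}{\phi'}+\frac{\varepsilon}{\phi'+M}.
\]
Let $G^0$ and $G^M$ be the convolution operators with multipliers $1/\phi'$ and $1/(\phi'+M)$. We have shown that $G_\infty\preceq(1-\varepsilon)G^0+\varepsilon G^M$.

The entries of $G^0$ are bounded, $|\eta^-|\le CR^3$, and $G^M\succeq I/3$. Thus every eigenvalue $t$ of $(G^0_{\eta^-})^{-1}G^M_{\eta^-}$ lies in $[R^{-4},1]$. On this interval, $1-\varepsilon(1-t)\le t^{\varepsilon'}$ with $\varepsilon'=c\varepsilon/\log R$. Therefore
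\[
 \det(G_\infty)_{\eta^-}\le(\det G^0_{\eta^-})^{1-\varepsilon'}(\det G^M_{\eta^-})^{\varepsilon'}.
\]

For $a\in\{0,M\}$, the loop-erasure formula~\cite[Section~9.5]{LL} says that $J'_s(\eta)\det G^a_\eta$, summed over the self-avoiding paths from $y$ to $z$, equals $G^a(y,z)$. Also $\det G^a_{\eta^-}\le2\det G^a_\eta$, since the ratio of the two determinants is a diagonal entry of a killed Green function.
For small $c$, the first bound in \eqref{eq:green} makes $e^{\pm cz_i/s}$ superharmonic for the killed walk that defines $G^M$. It follows that $G^M(y,z)\le CM^{-1}e^{-c|y-z|/s}$.
There are at most $CR^3$ possible endpoints $z$. By H\"older's inequality, the sum in the lemma is at most
\[
 R^Ce^{-c\varepsilon'\Lambda}\le R^Ce^{-c(\log R)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We hide the edges at $y$ whose length exceeds a small fraction of $|y|$. Set
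\[
 K=\Lambda^{30},\qquad \ell(y)=\max\{1,|y|/K\},\qquad
 J''(y,z)=\one_{\{|y|\le10R\}}J_{\ell(y)}(z-y).
\]
Note that $K\le R^{1/2}$ and that every vertex of $B_K$ is a star. By \eqref{eq:green} and \eqref{eq:Js},
\begin{equation}\label{eq:error}
 Gm(x)\le CK^\alpha\sum_{|y|\le10R}(1+|x-y|)^{\alpha-3}(1+|y|)^{-\alpha}\le CK^2.
\end{equation}
It remains to bound $g^\omega(x,0)$ from below.

\emph{Making the origin a root.}
Let $h(z)=g^\omega(z,0)/g^\omega(0,0)$ be the probability that the $\omega$-walk from $z$ visits $0$, with $h=0$ off $V$. Let $g^*$ be the Green function of this walk killed at $0$.
We work under
\[
 \PP^*(\omega)=\frac{g^\omega(0,0)}{G(0,0)}\PP(\omega)
 =\QQ(\omega)\,\frac{\det(I-P^\omega)_{V\setminus\{0\}}}{\det\Delta_{V\setminus\{0\}}}.
\]
Since $g^\omega(0,0)\ge1$, we have $\PP\le C\PP^*$.

The determinant in the numerator and its product with $h(z)$ are both sums over forests, and are affine in each row of $P^\omega$. Under $\QQ$ these rows are independent with mean $J$.
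So, for $D\subseteq V\setminus\{0\}$, the function $\EE^*[h\mid\omega|_{D^c}]$ is the hitting probability of $0$ for the walk that uses $J$ on $D$ and $P^\omega$ elsewhere. In particular,
\begin{equation}\label{eq:centered}
 \EE^*h(z)\le C(1+|z|)^{\alpha-3},\qquad
 \EE^*[\Delta h(y)\mid\omega|_{D^c}]=0\quad(y\in D).
\end{equation}
Here and below, $\Delta=I-J$ acts on functions on $\ZZ^3$. Define
\[
 A_r=\sum_zp_r(z)h(z),\qquad H(u)=\sum_zp(u,z)h(z)\quad(|u|\le10R).
\]
Then $\EE^*A_r\le Cr^{\alpha-3}$, and $A_r\asymp A_{r'}$ when $r\asymp r'$.

\emph{Visible paths are short.}
Suppose that $\Lambda s\le2R$, that $B(y,\Lambda s)\subseteq B_{10R}\setminus\{0\}$, and that $s\ge\ell$ on this ball. At a star $u$ of the ball, the jump law $p(u,\cdot)$ contains the component $J_s(\cdot-u)/m(u)$. Call a jump drawn from this component an \emph{$s$-jump}.
Let $q(y,s)$ be the probability, given $\omega$, that the $\omega$-walk from $y$ leaves the ball without making an $s$-jump.

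Let $\hat P$ be $P^\omega$ with the $s$-jumps removed. On the ball, its rows have $\QQ$-mean $J'_s$. By the loop-erasure formula and Jacobi's identity,
\[
 q(y,s)\le\sum_\eta\hat P(\eta)\det g^*_{\eta^-}
 =\sum_\eta\hat P(\eta)\,
 \frac{\det(I-P^\omega)_{V\setminus(\{0\}\cup\eta^-)}}{\det(I-P^\omega)_{V\setminus\{0\}}}.
\]
The numerator and $\hat P(\eta)$ depend on disjoint sets of rows. Taking expectations gives
\begin{equation}\label{eq:q}
 \EE^*q(y,s)\le\sum_\eta J'_s(\eta)\det(G_\infty)_{\eta^-}\le R^{-20}.
\end{equation}

We use this twice. First take $s=2\ell(y)$ with $K/2\le|y|\le2R$. If the visible path from $y$ leaves the ball before meeting a star, then $q(y,s)=1$. Hence, outside an event of $\PP^*$-probability $R^{-20}$,
\begin{equation}\label{eq:local}
 \text{the visible path from $y$ ends at a star $\rho(y)\in B(y,2\Lambda\ell(y))$.}
\end{equation}
In that case $h(y)=H(\rho(y))$.

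Next take $K/8\le r=|z|\le5R$ and $s=r/(4\Lambda)$. For $|u|\le2r$, \eqref{eq:Js} gives $p_s(\cdot-u)\le C\Lambda^3p_r$. Stopping the walk from $z$ after its first $s$-jump, or on leaving the ball, we get
\[
 h(z)\le C\Lambda^3A_r+q(z,s).
\]
For $K/4\le|u|\le3R$, \eqref{eq:Js} also gives $H(u)\le\max_{|z-u|\le|u|/2}h(z)+CA_{|u|}$. Since $\ell(u)\le4|u|/K$ and $3-\alpha\ge1$, summing over dyadic $r$ yields
\begin{equation}\label{eq:sup}
 \EE^*\mathcal H\le C\Lambda^4/K,\qquad
 \mathcal H:=\max_{K/4\le|u|\le3R}\ell(u)^{3-\alpha}H(u).
\end{equation}

\emph{A flux identity.}
Let $\psi$ be a smooth cutoff at scale $R$, equal to $1$ on $B_R$ and to $0$ off $B_{2R}$. Take a Whitney partition $\psi=\psi_0+\sum_D\psi_D$ with the following properties.
The function $\psi_0$ is supported in $B_K$, and $\psi_0(0)=1$. The sets $D$ are balls of bounded overlap, with centers $y_D$ and radii $\ell_D=\ell(y_D)$, intersected with $\{K/2\le|y|\le2R\}$. Each $\psi_D$ is supported in $D$ and satisfies $0\le\psi_D\le1$ and $|\nabla^2\psi_D|\le C\ell_D^{-2}$.
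By the symmetry of $J$, \eqref{eq:green} and \eqref{eq:Js},
\begin{equation}\label{eq:bump}
 |\Delta\psi|\le CR^{3-\alpha}p_R,\qquad
 |\Delta\psi_D|\le C\ell_D^{3-\alpha}p(y_D,\cdot).
\end{equation}
On $B_K$ we have $\Delta h=\delta_0/g^\omega(0,0)$. Therefore
\begin{equation}\label{eq:flux}
 \frac1{g^\omega(0,0)}=\sum_zh(z)\Delta\psi(z)-\sum_Dd_D,\qquad
 d_D:=\sum_z\psi_D(z)\Delta h(z).
\end{equation}
Since $\Delta\psi_D$ sums to zero, \eqref{eq:bump} gives
\begin{equation}\label{eq:dD}
 |d_D|\le C\ell_D^{3-\alpha}\sigma_D,\qquad
 \sigma_D:=\sum_zp(y_D,z)|h(z)-H(y_D)|.
\end{equation}
We test \eqref{eq:flux} against
\[
 F=\frac1{1+bA_R},\qquad b=\Lambda R^{3-\alpha}.
\]

\emph{Resampling one ball.}
Fix $D$, and obtain $\tilde\omega$ by resampling $\omega|_D$ from its conditional law under $\PP^*$. Tildes refer to $\tilde\omega$. By \eqref{eq:centered},
\[
 \EE^*[Fd_D]=\EE^*[(F-\tilde F)d_D].
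\]
Let $D^+=B(y_D,6\Lambda\ell_D)$. By \eqref{eq:Js},
\begin{equation}\label{eq:elliptic}
 p(u,\cdot)\le C\Lambda^6p(u',\cdot)\qquad(u,u'\in D^+).
\end{equation}
Suppose that \eqref{eq:local} holds for every $y\in D$ in both environments. The complementary event has probability at most $CR^{-17}$, and $|d_D|\le CR^3$.

Run the $\omega$-walk from $z$ until it reaches $0$ or leaves $V$, and follow the value of $\tilde h$ along it. Steps from outside $D$ have mean increment zero. Whenever the walk is at some $y\in D$, group its next steps into one stretch, which ends with the jump out of $\rho(y)\in D^+$.
The mean increment over this stretch is $\tilde H(\rho(y))-\tilde H(\tilde\rho(y))$. By \eqref{eq:elliptic}, it is at most $C\Lambda^6\tilde\sigma_D$ in absolute value. The final value of $\tilde h$ has mean $h(z)$. Averaging over $z$, we obtain
\[
 |A_R-\tilde A_R|\le C\Lambda^6\gamma_D\tilde\sigma_D,\qquad
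 \gamma_D:=\sum_zp_R(z)\sum_{u\in D^+:\ \omega(u)=*}g^*(z,u).
\]
By symmetry, also $|A_R-\tilde A_R|\le C\Lambda^6\tilde\gamma_D\sigma_D$.
Use the first bound when $\tilde\sigma_D\le\sigma_D$ and the second otherwise. Since $|F-\tilde F|=bF\tilde F|A_R-\tilde A_R|$, this gives
\[
 |F-\tilde F|\,\sigma_D\le C\Lambda^6b\bigl(F\gamma_D\sigma_D^2+\tilde F\tilde\gamma_D\tilde\sigma_D^2\bigr).
\]
The two terms have the same law. With \eqref{eq:dD}, we conclude that
\begin{equation}\label{eq:one-ball}
 |\EE^*[Fd_D]|\le C\Lambda^6\ell_D^{3-\alpha}\,\EE^*[bF\gamma_D\sigma_D^2]+CR^{-14}.
\end{equation}

\emph{Summing by entropy.}
For a star $u$, put
\[
 \Ent(u)=\sum_zp(u,z)h(z)\log h(z)-H(u)\log H(u).
\]
This is the mean increment of $h\log h$ in one step from $u$. Visible steps do not change $h$, and the final value of $h$ is $0$ or $1$. Hence
\[
 \sum_{u\ne0:\ \omega(u)=*}g^*(z,u)\Ent(u)=h(z)\log\frac1{h(z)}.
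\]
For a star $u\in D^+$, \eqref{eq:elliptic} and Pinsker's inequality give
\[
 \sigma_D^2\le C\Lambda^{12}\Bigl(\sum_zp(u,z)|h(z)-H(u)|\Bigr)^2\le C\Lambda^{12}H(u)\Ent(u).
\]
Each $u$ lies in at most $C\Lambda^3$ of the sets $D^+$, and $\ell(u)\asymp\ell_D$ there. By the concavity of $t\log(1/t)$,
\[
 \sum_D\ell_D^{3-\alpha}\gamma_D\sigma_D^2\le C\Lambda^{15}\,\mathcal H\,A_R\log(1/A_R).
\]
Moreover, $bFA_R\log(1/A_R)\le1+\log b\le C\Lambda$. There are at most $CR^3$ sets $D$, so \eqref{eq:one-ball} and \eqref{eq:sup} imply
\begin{equation}\label{eq:all-balls}
 \sum_D|\EE^*[Fd_D]|\le C\Lambda^{26}/K+CR^{-11}\le C/\Lambda.
\end{equation}

\emph{Conclusion.}
By \eqref{eq:bump}, $F\sum_zh(z)\Delta\psi(z)\le CR^{3-\alpha}/b=C/\Lambda$. Multiplying \eqref{eq:flux} by $F$ and using \eqref{eq:all-balls}, we find
\[
 \EE F=G(0,0)\,\EE^*\bigl[F/g^\omega(0,0)\bigr]\le C/\Lambda.
\]
So $A_R\ge1/b$ with $\PP$-probability $1-O(1/\Lambda)$.
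If \eqref{eq:local} holds at $x$, then \eqref{eq:Js} gives $p(\rho(x),\cdot)\ge cK^{-3}p_R$. For large $R$, with $\PP$-probability at least $1/2$, we therefore have
\[
 g^\omega(x,0)\ge h(x)\ge cK^{-3}A_R\ge cK^{-3}\Lambda^{-1}R^{\alpha-3}.
\]
Inserting this and \eqref{eq:error} in \eqref{eq:toppling} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:size}}\label{sec:size}

The upper bound comes from the wave decomposition of~\cite{IKP} and the local connectivity argument for massive spanning forests in~\cite[Section~4]{Cai}. The lower bound then follows from Proposition~\ref{prop:lower}.

We keep the hypothesis \eqref{eq:general}. Let $X$ be the walk with kernel $J$ and unit jump rate. By the local central limit theorem and Doob's inequality when $\alpha=2$, and by~\cite{BL} when $\alpha<2$, we have for $t,u\ge1$
\begin{equation}\label{eq:heat}
\begin{gathered}
 \PP_0(X_t=z)\le Ct^{-3/\alpha},\qquad
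 \PP_0(X_t=z)\ge c_ut^{-3/\alpha}\quad\text{if }|z|\le ut^{1/\alpha},\\
 \PP_0\Bigl(\sup_{s\le t}|X_s|\ge ut^{1/\alpha}\Bigr)\le Cu^{-\alpha}.
\end{gathered}
\end{equation}
Let $T^*$ be the weighted spanning forest of $V$ with roots $0$ and $\partial$, and let $W$ be the tree of $0$.

\begin{proposition}\label{prop:wave}
Assume \eqref{eq:general}. For every finite $V\ni0$ and every $n\ge1$,
\[
 \EE\min\{|W|,n\}\le Cn^{\alpha/3}.
\]
\end{proposition}

\begin{proof}
Enlarging $V$ increases $W$ stochastically~\cite[Section~10.1]{LP}, so we may assume that $V$ is a cube.
For $0<\mu\le1$, mark $V$ with an independent Poisson process of intensity $\mu$. Let $\mathcal T$ be the union of the branches of $T^*$ from the marks. Let $\sigma$ be the hitting time of $\mathcal T\cup V^c$ by an independent copy of $X$ started at $0$.
Run Wilson's algorithm from the marks first. The symmetry of the Green function gives
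\begin{equation}\label{eq:marks}
 \EE\bigl[|W|e^{-\mu|W|}\bigr]=\sum_z\PP(z\in W,\ W\text{ has no mark})\le\EE\sigma.
\end{equation}
We show that $\EE\sigma\le CR^\alpha$, where $R=\lceil\mu^{-1/3}\rceil$.

\emph{Local pieces of $\mathcal T$.}
Let $\mathfrak F$ be the spanning forest of $V\setminus\{0\}$ obtained from Wilson's algorithm when the walks are absorbed at $0$ and $\partial$ and are also killed at rate $M=R^{-\alpha}$.
On the edges inside $V\setminus\{0\}$, the forests $T^*$ and $\mathfrak F$ are determinantal, with kernels $\nabla\Delta_{V\setminus\{0\}}^{-1}\nabla^*$ and $\nabla(\Delta_{V\setminus\{0\}}+M)^{-1}\nabla^*$, where $\nabla$ is the weighted gradient. Ordered kernels give stochastically ordered processes~\cite[Theorem~2.9]{Lyons}. We may therefore couple the forests so that $\mathfrak F\subseteq T^*$ on these edges. Every path of $\mathfrak F$ between two marks then lies in $\mathcal T$.

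Tile $\ZZ^3$ by cubes of side $R$, and let $Q$ be one of them. Let $g_M$ be the Green function of $X$ killed at rate $M$. By \eqref{eq:heat},
\[
 g_M\ge cR^{\alpha-3}\ \text{ on }Q\times Q,\qquad
 \mathcal B:=\sum_zg_M(0,z)^2\le CR^{2\alpha-3}.
\]
The intersection local time of two independent killed walks started in $Q$ thus has mean at least $cR^{2\alpha-3}$. Its second moment is at most $4\mathcal B^2$; see~\cite[Section~4]{Cai}. So the two walks intersect with probability at least $c$.
By~\cite[Lemma~1.2]{LPS}, the second walk hits the loop-erasure of the first with at least $2^{-8}$ times that probability. By \eqref{eq:heat}, we may also require that both walks stay in $Q^+$, a concentric dilation of $Q$ by a large constant.

Suppose that $Q^+\subseteq V\setminus\{0\}$, and generate $\mathfrak F$ from stacks of arrows~\cite[Section~4.1]{LP}. If $Q$ has exactly two marks, run Wilson's algorithm from them in a random order, abandoning the run if a walk leaves $Q^+$. If the run is completed and the second walk hits the first branch, let $\Gamma_Q$ be the part of that branch from its start to the hitting point. In all other cases, put $\Gamma_Q=\varnothing$.
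The order in which cycles are popped is irrelevant, so $\Gamma_Q\subseteq\mathcal T$. Sets $\Gamma_Q$ belonging to disjoint cubes $Q^+$ are independent.

Start a further killed walk from a uniform point of $Q$. Given the first branch, let $\pi$ be the probability that this walk hits the branch before leaving $Q^+$. The new walk and the walk from the second mark are exchangeable. Hence, with conditional probability at least $\pi^2/2$, both hit the branch and the new hitting point comes no later along it.
By the previous estimate and Jensen's inequality, the new walk hits $\Gamma_Q$ with probability at least $c$.

Using \eqref{eq:heat} once more, we find a constant $C_1$ such that, from any point of $Q$, the walk $X$ hits $\Gamma_Q$ within time $C_1R^\alpha$ with probability at least $c$. This probability is averaged over $\Gamma_Q$.
If instead $Q^+\not\subseteq V$, the walk leaves the cube $V$ within that time with probability at least $c$.

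\emph{The hitting time.}
Let $Q_i$ be the cube containing $X$ at time $t_i=iC_1R^\alpha$. Call $i$ \emph{fresh} if $Q_i^+$ contains neither $0$ nor any point of $Q_k^+$ for a fresh $k<i$. Each fresh index gives a new trial, which forces $\sigma\le t_{i+1}$ with conditional probability at least $c$.

Since $\sum_ii^{-3/\alpha}<\infty$, the number of times $t_i$ at which $X$ lies in a given ball of radius $CR$ has a uniform exponential tail. If fewer than $\sqrt k$ of the first $k$ indices are fresh, then some ball of this radius, centered at $0$ or at one of the points $X_{t_i}$ with $i\le k$, receives $c\sqrt k$ such visits. Consequently,
\[
 \PP(\sigma>t_{k+1})\le Cke^{-c\sqrt k},
\]
and $\EE\sigma\le CR^\alpha\le C\mu^{-\alpha/3}$.
Integrating \eqref{eq:marks} over $0<\mu\le1/n$ gives $\EE[1-e^{-|W|/n}]\le Cn^{\alpha/3-1}$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
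For $s\in\RR$, let $u^s$ be the least function with $u^s(0)=s$ that satisfies $u^s\equiv\theta$ and $\Delta u^s\ge0$ on $V\setminus\{0\}$. Put $I(s)=\Delta u^s(0)$.
By Lemma~\ref{lem:burn}(ii), $u^{s+1}-u^s=\one_{W_s}$, where $W_s$ has the law of $W$. In particular, $I(s+1)\ge I(s)$.
The function $u_t$ in \eqref{eq:odometer} equals $u^s$ for the least $s\in\theta(0)+\ZZ$ with $I(s)\ge t$. Hence
\[
 N=\sum_{s\in\theta(0)+\ZZ}\one_{\{0\le I(s)<1\}}\one_{W_s}.
\]
By \eqref{eq:shift}, the law of $(I(s)-s/G(0,0),W_s)$ does not depend on $s$. Averaging over $\theta(0)$ turns the sum into an integral over $s\in\RR$. Proposition~\ref{prop:wave} then gives
\begin{equation}\label{eq:upper}
 \EE\min\{\|N\|,n\}\le G(0,0)\,\EE\min\{|W|,n\}\le Cn^{\alpha/3}.
\end{equation}
Thus $\PP(\|N\|\ge n)\le Cn^{\alpha/3-1}$.

For the lower bound, suppose that $\chi$ grows at most like a power of the logarithm. Put $R=n^{1/3}(\log n)^{C_2}$, and let $Z$ count the toppled vertices in $B_{2R}\setminus B_R$. For large $n$ we have $B_{20R}\subseteq V$, so Proposition~\ref{prop:lower} and \eqref{eq:upper} give
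\[
 R^\alpha(\log R)^{-C}\le\EE Z\le Cn^{\alpha/3}+CR^3\,\PP(Z\ge n).
\]
Choose $C_2$ large enough that the term $Cn^{\alpha/3}$ is at most half of the left side. Then
\[
 \PP(|\Av|\ge n)\ge n^{\alpha/3-1}(\log n)^{-C}.
\]
Taking $\alpha=2$ proves \eqref{eq:size}.
\end{proof}

\section{Further applications}\label{sec:further}

\subsection{Stable kernels}

For $3/2<\alpha<2$, the walk with jumps of order $|x|^{-3-\alpha}$ is in the non-mean-field regime considered in~\cite[Section~5.2]{Cai}. Its loop-erasure has a growth exponent whose value is unknown, but the avalanche exponents can be determined.

\begin{theorem}\label{thm:stable}
Let $3/2<\alpha<2$, and let $J$ be a symmetric probability distribution on $\ZZ^3$ with $J(x)\asymp(1+|x|)^{-3-\alpha}$. Under the conditions on $x$, $n$ and $V$ in Theorems~\ref{thm:point} and~\ref{thm:size},
\begin{gather*}
 |x|^{\alpha-3}(\log|x|)^{-C}\le\PP(N(x)\ge1)\le C|x|^{\alpha-3},\\
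 n^{\alpha/3-1}(\log n)^{-C}\le\PP(|\Av|\ge n)\le\PP(\|N\|\ge n)\le Cn^{\alpha/3-1}.
\end{gather*}
\end{theorem}

\begin{proof}
This is the case $\chi\equiv1$ of \eqref{eq:general}. The first line follows from \eqref{eq:dhar}, \eqref{eq:green} and Proposition~\ref{prop:lower}. The second was proved in Section~\ref{sec:size}.
\end{proof}

\subsection{Lighter tails}

When the kernel has more than two moments, the method loses a power of $|x|$. This loss vanishes as the tail approaches $|x|^{-5}$.

\begin{proposition}\label{prop:light}
Let $0<\delta\le1/100$, and let $J$ be a symmetric probability distribution on $\ZZ^3$ with $J(x)\asymp(1+|x|)^{-5-\delta}$. For large $|x|$ and every finite $V\supseteq B_{10|x|}$,
\[
 |x|^{-1-152\delta}\le\PP(N(x)\ge1)\le C|x|^{-1}.
\]
\end{proposition}

\begin{proof}
Use \eqref{eq:dhar}, \eqref{eq:green} and Proposition~\ref{prop:lower}, with $\alpha=2$ and $\chi(r)=r^\delta$.
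\end{proof}

\begin{remark}\label{rem:nn}
We do not obtain the exponent for the nearest-neighbor kernel, and the obstruction is the cost of hiding edges. Hiding a fraction $\varepsilon$ of the edges in $B_R$ makes $Gm$ of order $\varepsilon R^2$. A branch that crosses $B_R$ has about $R^\beta$ edges, so it meets a hidden one only when $\varepsilon$ is at least about $R^{-\beta}$. The error in \eqref{eq:toppling} is then $R^{2-\beta}$, which is the loss already present in the last-wave bound.
For the kernels \eqref{eq:kernel}, Lemma~\ref{lem:short} shows that the branches can be cut at a polylogarithmic cost instead.
\end{remark}

\end{document}
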